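\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator*{\Res}{Res}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\bA{{\mathbf A}}
\def\bB{{\mathbf B}}
\def\bQ{{\mathbf Q}}
\def\kk{{\mathbf k}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\oM{\overline{M}}
\def\ctop{c_{\rm top}}
\def\csm{c^{\rm SM}}
\def\vir{^{\rm vir}}

\title[Top Chern classes of the moduli of vector bundles]{Top Chern classes of the moduli of vector bundles: integral vanishing and arbitrary degree}
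\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Fix a smooth projective curve $Y$ of genus $g\ge2$ over an algebraically closed field $\kk$. The stable bundles on $Y$ of rank $r$ and degree $d$ form a smooth variety $M_{r,d}$ of dimension $r^2(g-1)+1$. It is open in the projective moduli space $\oM_{r,d}$ of semistable bundles, and the two agree when $\gcd(r,d)=1$. In that case, and for $\kk=\CC$, it is known that
\begin{equation}\label{NR}
c_i(M_{r,d})=0\ \text{ in }H^{2i}(M_{r,d},\ZZ)\qquad\text{for } i>r(r-1)(g-1).
\end{equation}
In this paper we lift \eqref{NR} to algebraic cycles with integer coefficients, in every characteristic. We also find the exact range of vanishing when $r$ and $d$ have a common factor.

For $r=2$, statement \eqref{NR} was conjectured by Newstead and Ramanan and proved by Gieseker \cite{Gie}, and again by Zagier \cite{Zag}. Earl and Kirwan \cite{EK} proposed it in all ranks and predicted that the bound is optimal. Kiem and Li \cite{KL1} carried Gieseker's degeneration over to rank three and obtained the vanishing for $i>6g-5$. Teleman and Woodward \cite{TW1,TW2} then deduced the general case from their index formula. Their theorem concerns rational cohomology, and covers all reductive groups as long as the moduli space is a compact orbifold. It implies \eqref{NR} because $H^*(M_{r,d},\ZZ)$ is torsion free \cite{AB}.

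These proofs either vary the curve or test against cohomology classes, so they do not control rational equivalence. Teleman and Woodward ask in \cite{TW1} whether the vanishing holds in algebraic $K$-theory.

Our argument does not use \eqref{NR}. Up to a trivial line, the tangent bundle of $M_{r,d}$ is a limit of the bundles with fibers $H^1(\End E\otimes P)$, where $P$ is a general line bundle of degree zero. These spaces are the obstructions to deforming a twisted endomorphism $\phi:E\to E\otimes P$. We therefore study the scheme $\bQ$ of triples $(E,\phi,\sigma)$, where $\sigma$ is a list of $N$ sections that generically generate $E$ under $\phi$. It has three useful features.
\begin{enumerate}
\item For large $N$ and coprime $r,d$, suitable linear conditions on $\sigma$ cut out of $\bQ$ a projective bundle over $M_{r,d}$.
\item A torus acts on $\bQ$. At a fixed point, $(E,\phi)$ is a direct sum of pairs that are generically cyclic.
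\item The characteristic polynomials of these summands give $r(g-1)$ independent linear forms on the obstruction space.
\end{enumerate}
Each linear form accounts for one vanishing Chern class. The passage to the fixed locus inverts no integer, and we arrive at the following.

\begin{theo}\label{main1}
Let $\gcd(r,d)=1$. Then
$$c_i(T_{M_{r,d}})=0\qquad\text{for } i>r(r-1)(g-1)$$
in the Chow ring $\CH^*(M_{r,d})$ with integer coefficients. The same holds for the Chern classes in the algebraic Grothendieck ring $K^0(M_{r,d})$ and, if $\operatorname{char}\kk=0$, in the algebraic cobordism ring $\Omega^*(M_{r,d})$.
\end{theo}

The Chern classes of $T_M$ in $K^0$ are, up to sign, the $\gamma$-classes of $\Omega^1_M$. So the theorem answers the question of \cite{TW1} for $M=M_{r,d}$: the polynomial $\sum_p[\Omega^p_M]y^p$ is divisible by $(1+y)^{r(g-1)+1}$ in $K^0(M)[y]$. The theorem also holds for bundles with fixed determinant, since the fibers of the determinant map have trivial normal bundle.

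Now let $\kk=\CC$ and let $r$ and $d$ be arbitrary. In general $M_{r,d}$ is not compact and $\oM_{r,d}$ is singular, so we use Chern--Schwartz--MacPherson classes \cite{Mac}. For a constructible subset $Z\subset\oM_{r,d}$, let $\csm_j(Z)\in\CH_j(\oM_{r,d})_\QQ$ be the component of \emph{dimension} $j$ of the class of $1_Z$. Let $\Theta$ be the class of the theta line bundle \cite{DN}, scaled so that its pull-back to the base of any family $E$ is
\begin{equation}\label{theta}
\Theta=-c_1(R\pi_*E)+(d/r+1-g)\,c_1(E|_o).
\end{equation}
Here and below $\pi$ is the projection along $Y$, and $o\in Y$ is a fixed point. Define numbers $\tau_j$ by
$$\sum_{j\ge1}\tau_jz^j=\log\sum_{j\ge0}(j!)^{g-1}z^j .$$
They are positive, because $j!\,\tau_j$ counts the $g$-tuples of permutations of $j$ letters that generate a transitive group. We write $\mob$ for the M\"obius function and $\varphi$ for Euler's function.

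\begin{theo}\label{main2}
Let $m=\gcd(r,d)$, and let $\ell$ be the product of the distinct primes dividing $m$.

\noindent{\rm(a)} Put $j_0=\frac r\ell(g-1)+1$. Then $\csm_j(M_{r,d})=0$ for $j<j_0$, and
$$\int e^\Theta\cap\csm_{j_0}(M_{r,d})=\mob(\ell)\,\ell^{\,j_0-2}\,\tau_{r/\ell}\ne0 .$$
{\rm(b)} Put $j_1=\frac rm(g-1)+1$. Then $\csm_j(\oM_{r,d})=0$ for $j<j_1$, and
$$\int e^\Theta\cap\csm_{j_1}(\oM_{r,d})=\varphi(m)\,m^{\,j_1-2}\,\tau_{r/m}\ne0 .$$
\end{theo}

Thus the range in \eqref{NR} is valid exactly when $m=1$, and it is then optimal. For $r=2$ and $d$ odd, the value $\tau_2=(2^g-1)/2$ agrees with \cite[\S5]{EK}. Unlike Theorem \ref{main1}, Theorem \ref{main2} is proved with rational coefficients only.

We draw on several earlier ideas. Marian \cite{Mar} and Marian--Oprea \cite{MO} reach intersection numbers on $M_{r,d}$ by localization on Quot schemes of trivial bundles of large rank, and our $\bQ$ adds $\phi$ to their construction. The linear forms in (3) are cosections in the sense of Kiem--Li \cite{KL2}. They play the role that the semiregularity map plays for stable pairs on a surface \cite{KT}. Our reduction to the fixed locus follows the usual proof of the localization theorem, as in \cite{EG}. Lemma \ref{funeq} is a version, for constructible functions, of Reineke's functional equation for framed quiver moduli \cite{Rei}. The sum \eqref{eps} has the shape of the multiple cover formula of Joyce--Song \cite{JS}.

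Section 1 constructs the spaces of triples. Section 2 produces the cosections and carries out the localization. Both theorems are proved in Section 3, apart from one intersection number, which is computed in the Appendix.

\section{Maximal subbundles and twisted triples}

This section introduces a smooth Quot scheme $R$ lying over $\oM_{r,d}$, and a larger space of triples that carries a torus action. We do not assume that $r$ and $d$ are coprime. We write $\mu=d/r$ and $(r,d)=m(r_0,d_0)$ with $m=\gcd(r,d)$.

\subsection{An auxiliary bundle}

Put $N=2r^3g$. Let $v$ be the integer for which
$$\delta=N(\mu+1-g)-v\qquad\text{satisfies}\qquad r(g-1)<\delta\le r(g-1)+1 .$$
Let $V$ be a bundle of rank $N$ and degree $-v$. For a bundle $E$ of rank $j$, Riemann--Roch gives $\chi(E\otimes V)=j\delta+N(\deg E-j\mu)$. Since $\deg E-j\mu\in\frac1r\ZZ$ and $r\delta-N/r<-r^2(g-1)$, we have
\begin{equation}\label{gap}
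\chi(E\otimes V)<-r^2(g-1)\qquad\text{if } 1\le\rank E\le r\text{ and }\mu(E)<\mu .
\end{equation}

\begin{lemm}\label{V}
One can choose $V$ so that

\noindent{\rm(a)} every nonzero subsheaf of $V$ of rank at most $r$ has slope at most $-\mu$;

\noindent{\rm(b)} $H^1(E\otimes V)=0$ for every semistable $E$ of slope $\mu$ and rank at most $r$.
\end{lemm}

\begin{proof}
For a general $V$, every exact sequence of bundles $0\to F\to V\to I\to0$ has $\chi(F,I)\ge0$. We recall this dimension count, which goes back to Lange \cite{Lan}. The stack of such sequences of a given numerical type has dimension
$$-\chi(F,F)-\chi(I,I)-\chi(I,F)=-\chi(V,V)+\chi(F,I).$$
It is representable over the stack of bundles $V$, which has dimension $-\chi(V,V)$. Over a bounded open set of bundles only finitely many types with $\chi(F,I)<0$ occur, and none of them dominates.

Take such a $V$. If (a) fails, it fails for a saturated subsheaf $F$, of rank $j\le r$ say. Then $\chi(F,V/F)=\chi(F^\vee\otimes V)+j^2(g-1)<0$ by \eqref{gap}, which is impossible.

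If (b) fails, there is a nonzero map $V\to E^\vee\otimes\omega_Y$. Let $F$ be its kernel and $I$ its image, of rank $j\le r$. The slope of $I^\vee\otimes\omega_Y$ is at least $\mu$. Hence
$$\chi(F,I)=-\chi(I^\vee\otimes\omega_Y\otimes V)+j^2(g-1)\le-j\delta+j^2(g-1)<0,$$
which is again impossible.
\end{proof}

The bundle $V$ is a subsheaf of $L^{\oplus N}$ for a sufficiently ample line bundle $L$. Replacing $V$ by $V\otimes L^{-1}$ and every $E$ by $E\otimes L$ changes neither $\delta$ nor the statements of the theorems. So we assume from now on that $V\subset\cO_Y^{\oplus N}$. The quotient has length $v$.

For $0\le n\le m$, let $R_n$ be the Quot scheme of subsheaves $E^\vee\subset V$ with $E$ of rank $nr_0$ and degree $nd_0$. Put $R=R_m$. By (a), every such $E$ is semistable and $E^\vee$ is saturated in $V$. By (b), $\Ext^1(E^\vee,V/E^\vee)=0$. Thus $R_n$ is smooth and projective, and
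\begin{equation}\label{TR}
[T_{R_n}]=[\pi_*(E\otimes V)]-[R\pi_*\End E].
\end{equation}
Lemma \ref{V}, the inequality \eqref{gap} and the bound $\delta>r(g-1)$ remain true, for the same $V$, when $(r,d)$ is replaced by $(nr_0,nd_0)$. We use nothing else about $V\subset\cO_Y^{\oplus N}$, so what we prove for $R$ holds for each $R_n$ with $n\geq 1$.

If $m=1$, then (a) shows that every nonzero map $E^\vee\to V$ with $E\in M_{r,d}$ is injective. In this case $R$ is the projective bundle of lines in $\pi_*(\cE\otimes V)$ over $M_{r,d}$, where $\cE$ is a universal bundle. The rank of $\pi_*(\cE\otimes V)$ is $r\delta>0$.

\subsection{The moduli of triples}

Let $S$ be a smooth quasi-projective variety and $P$ a line bundle on $Y\times S$.

\begin{defi}
A $P$-triple over an $S$-scheme $S'$ consists of a bundle $E$ on $Y\times S'$ of rank $r$ and fiber degree $d$, a map $\phi:E\to E\otimes P$, and sections $\sigma=(\sigma_1,\dots,\sigma_N)$ of $E$. We require that the maps $\phi^j\sigma_a:P^{-j}\to E$, for $0\le j<r$ and $1\le a\le N$, generate $E$ at the generic point of every fiber.
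\end{defi}

The torus $G=\mathbb G_m^N$ acts on triples by scaling the $\sigma_a$. We denote its standard characters by $t_1,\dots,t_N$. Let $\bB(P)$ be the scheme, affine over $S$, that represents sections of $\bigoplus_{i=1}^rP^i$ along $Y$. The coefficients of the characteristic polynomial of $\phi$ define a point of $\bB(P)$.

\begin{lemm}\label{Q}
{\rm(a)} The $P$-triples are represented by a scheme $\bQ(P)$. It has an equivariant closed embedding in $\PP(\Lambda)\times\bB(P)$ for some representation $\Lambda$ of $G$.

\noindent{\rm(b)} Over the fixed subscheme $\bQ(P)^G$ we have $(E,\phi)=\bigoplus_a(E_a,\phi_a)$, where $\sigma_a$ is a section of $E_a$ and is a cyclic vector for $\phi_a$ at the generic point of every fiber.

\noindent{\rm(c)} If a closed point is not fixed, then some character $t_a/t_b$ with $a\ne b$ is trivial on its stabilizer group scheme.
\end{lemm}

\begin{proof}
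Put $U=\bigoplus_{j=0}^{r-1}P^j$. A triple gives a fiberwise injective map $E^\vee\to U^{\oplus N}$, hence a point of the relative Quot scheme $\Quot$ of $U^{\oplus N}$. A point of $\bB(P)$ defines a transposed companion matrix $U\to U\otimes P$, which we let act diagonally on $U^{\oplus N}$. By Cayley--Hamilton, the matrix attached to the characteristic polynomial of $\phi$ preserves $E^\vee$ and induces the transpose of $\phi$ on it.

Conversely, consider the locus in $\Quot\times_S\bB(P)$ where the matrix preserves the subsheaf and the induced map has the given characteristic polynomial. Both conditions are closed, and a point of this locus determines a triple. The two constructions are mutually inverse. Grothendieck's embedding of $\Quot$ is equivariant, so (a) follows.

A subsheaf of $U^{\oplus N}$ is invariant under a subgroup scheme $\Gamma\subset G$ if and only if it is the direct sum of its $\Gamma$-weight spaces. Taking $\Gamma=G$ gives (b). If the $t_a$ have distinct restrictions to $\Gamma$, then a $\Gamma$-invariant subsheaf is $G$-invariant. This gives (c).
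\end{proof}

\begin{lemm}\label{ss}
Suppose $P$ has degree zero on the fibers. If $(E,\phi,\sigma)$ is a closed point of $\bQ(P)$ with $\sigma\in H^0(E\otimes V)\subset H^0(E)^{\oplus N}$, then $E$ is semistable.
\end{lemm}

\begin{proof}
Suppose not, and let $E''=E/E'$ be the last quotient of the Harder--Narasimhan filtration. Its dual is semistable of slope greater than $-\mu$, so the composite $(E'')^\vee\to E^\vee\to V$ is zero by Lemma \ref{V}(a). Hence all $\sigma_a$ lie in $E'$. Also $\Hom(E',E''\otimes P)=0$, so $\phi$ preserves $E'$. Then the $\phi^j\sigma_a$ do not generate $E$ generically.
\end{proof}

\section{Cosections and localization}

In this section we cut out $\bQ(P)$ by a section of a vector bundle, and prove a vanishing theorem for the localized top Chern class of that section.

\subsection{Localized top Chern classes}

All schemes are quasi-projective over $\kk$. Let $A_*$ be one of three theories: the Chow groups, the Grothendieck group of coherent sheaves, or (in characteristic zero) algebraic cobordism. On smooth varieties we also write $A^*$. We use the following standard properties; see \cite{Ful}, \cite{Qui} and \cite{LM}.

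\smallskip
\noindent(A1) For $Z\subset X$ closed, $A_*(Z)\to A_*(X)\to A_*(X-Z)\to0$ is exact. Pull-back to a torsor under a vector bundle is bijective. The projective bundle formula holds.

\smallskip
\noindent(A2) Chern classes satisfy the Whitney formula. For line bundles $L$ and $L'$, the class $c_1(L\otimes L'^{-1})$ is $c_1(L)-c_1(L')$ times an invertible operator.

\smallskip
\noindent(A3) A section $\rho$ of a bundle $\cF$ on $X$, with zero scheme $Z$, defines a refined Gysin map $\rho^!:A_*(X)\to A_*(Z)$. It commutes with projective push-forward, smooth pull-back and Chern classes, and its composite with $A_*(Z)\to A_*(X)$ is $\ctop(\cF)$. If $X$ is smooth and $\rho$ is transverse to zero, then $\rho^![X]=[Z]$. If $\rho$ lies in a subbundle $\cF'$, then $\rho^!$ is $\ctop(\cF/\cF')$ times the map defined by $\rho$ as a section of $\cF'$.

\smallskip
In $K$-theory, $c_1(L)=1-[L^\vee]$ and $\rho^!$ is the tensor product with the Koszul complex. The next lemma is an elementary form of the cone reduction in \cite{KL2}.

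\begin{lemm}\label{reduce}
In the situation of {\rm(A3)}, let $I$ be the ideal of $Z$ and let $\cH$ be a bundle on $X$. Suppose $\kappa:\cF|_Z\to\cH|_Z$ is a surjection with $\kappa(\rho)=0$ in $\cH\otimes I/I^2$. Then the image of $\rho^!$ lies in $\ctop(\cH)\cap A_*(Z)$.
\end{lemm}

\begin{proof}
By \cite{Jou}, some torsor under a vector bundle on $X$ is an affine scheme. By (A1) we may therefore assume that $X$ is affine. Extend $\kappa$ to $X$. Then $\kappa(\rho)\in I^2\cH$. Evaluation at $\rho$ maps $I\cdot\Hom(\cF,\cH)$ onto $I^2\cH$, so we can change the extension to achieve $\kappa(\rho)=0$. In a neighborhood of $Z$ the map $\kappa$ is surjective, and $\rho$ lies in the subbundle $\ker\kappa$. Now apply (A3).
\end{proof}

\subsection{The cosection on the fixed locus}\label{setup}

We assume from here on that $P$ has degree zero on the fibers, and that the sheaves $\cH_i=R^1\pi_*P^i$ on $S$ are locally free for $1\le i\le r$. Write $\bQ=\bQ(P)$ and $\bB=\bB(P)$. The characteristic polynomial gives a projective morphism $q:\bQ\to\bB$.

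Choose an effective divisor $D\subset Y$ so large that $H^1(\End E\otimes P(D))=0$ at every point of $\bQ$. Put
$$\bA=\bQ(P(D)),\qquad \cF=\pi_*\bigl(\End E\otimes P(D)|_D\bigr).$$
The polar part of $\phi$ is a $G$-invariant section $\rho$ of the bundle $\cF$ on $\bA$, and its zero scheme is $\bQ$. We do not need $\bA$ to be smooth.

For a list $\lambda=(r_1,\dots,r_N)$ of non-negative integers with sum $r$, let $\bA_\lambda$ be the open and closed part of $\bA^G$ where $\rank E_a=r_a$ for all $a$. Put
$$\cH_\lambda=\bigoplus_{a=1}^N\bigoplus_{i=1}^{r_a}\cH_i .$$

\begin{lemm}\label{cosection}
The restriction of $\rho$ to $\bA_\lambda$ satisfies the hypothesis of Lemma \ref{reduce} with $\cH=\cH_\lambda$ and a $G$-invariant map $\kappa$.
\end{lemm}

\begin{proof}
Let $Z=\bA_\lambda\cap\bQ$, with ideal $I$. Let $p_i$ be the coefficient of degree $i$ of the characteristic polynomial. On $Y\times Z$, projection to the diagonal blocks followed by the derivatives $dp_i$ at $\phi_a$ gives a map
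\begin{equation}\label{dp}
\End E\otimes P\longrightarrow\bigoplus_a\End E_a\otimes P\longrightarrow\bigoplus_a\bigoplus_{i=1}^{r_a}P^i .
\end{equation}
Define $\kappa$ as the composite $\cF|_Z\to R^1\pi_*(\End E\otimes P)\to\cH_\lambda|_Z$ of the connecting map with the map induced by \eqref{dp}.

The connecting map is surjective by the choice of $D$. In any characteristic,
$$dp_i(\xi)=-\operatorname{tr}\bigl((\phi_a^{i-1}+p_1\phi_a^{i-2}+\dots+p_{i-1})\,\xi\bigr).$$
These $r_a$ linear forms are independent wherever $\phi_a$ has a cyclic vector. By Lemma \ref{Q}(b), the map \eqref{dp} is generically surjective on every fiber. It is therefore surjective on $H^1$, and so $\kappa$ is surjective.

To compute $\kappa(\rho)$, let $Z'$ be an affine open subset of the subscheme defined by $I^2$. Let $Y^\circ\subset Y$ be an affine neighborhood of $D$. On $Y^\circ\times Z'$ we can write $\phi_a=\psi+\xi$, where $\psi$ has no pole and $\xi$ is a section of $I\cdot\End E_a\otimes P(D)$. The polar part of $\xi$ is the block $\rho_a$ of $\rho$. Since $I^2=0$ on $Z'$,
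$$p_i(\phi_a)=p_i(\psi)+dp_i(\xi).$$
So $p_i(\phi_a)$ is a global section of $P^i(D)$ on $Y\times Z'$, and its polar part is $dp_i(\rho_a)$. The connecting map to $H^1(Y\times Z',P^i)=\cH_i\otimes\cO_{Z'}$ kills the polar part of a global section. Since $\cH_i$ is locally free, $\cH_i\otimes I/I^2$ injects into $\cH_i\otimes\cO_{Z'}$. Hence $\kappa(\rho)=0$.
\end{proof}

\subsection{Reduction to the fixed locus}

\begin{prop}\label{key}
Let $\alpha\in A^*(S)$ satisfy $\alpha\cdot\ctop(\cH_\lambda)=0$ for all $\lambda$. Then for every scheme $T$ and every $\beta\in A_*(\bA\times T)$,
$$\alpha\cap q_*\rho^!\beta=0\qquad\text{in }A_*(\bB\times T).$$
\end{prop}

\begin{proof}
Let $X=\bA\times T$, with $G$ acting trivially on $T$. Take the embedding of $\bA$ from Lemma \ref{Q}(a), and choose coordinates on $\Lambda$ that are eigenvectors for $G$. Stratify $X$ according to which coordinates are nonzero. The stabilizer is constant along each stratum. The characters that are trivial on it are exactly the weights of the Laurent monomials of degree zero in the nonzero coordinates. By Lemma \ref{Q}(c), every stratum outside $X^G$ thus carries an invertible function of weight $t_a/t_b$ for some $a\ne b$. Let $\Delta\in\ZZ[w_1,\dots,w_N]$ be the product of the corresponding differences $w_a-w_b$, one for each such stratum.

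Fix $n\ge\deg\Delta$ and form the mixed space
$$X_G=\bigl(X\times(\mathbb A^{n+1}-0)^N\bigr)/G\longrightarrow\Pi=(\PP^n)^N .$$
The bundle $\cF$, the section $\rho$ and the map $q$ descend to the mixed spaces. Let $w_a$ act as the first Chern class of the line bundle attached to $t_a$. By (A2), the factor of $\Delta$ attached to a stratum annihilates $A_*$ of the mixed space of that stratum. We remove the strata one at a time, starting with the open ones, and apply (A1). This shows that $\Delta\cap A_*(X_G)$ lies in the image of $A_*(X^G\times\Pi)$.

By Lemmas \ref{reduce} and \ref{cosection}, the map $\alpha\cap\rho^!$ is zero on $A_*(X^G\times\Pi)$. Hence for every $\tilde\beta\in A_*(X_G)$, the class $\zeta=\alpha\cap q_*\rho^!\tilde\beta$ satisfies $\Delta\cdot\zeta=0$ in
$$A_*(\bB\times T\times\Pi)=A_*(\bB\times T)[w_1,\dots,w_N]/(w_1^{n+1},\dots,w_N^{n+1}).$$
The polynomial $\Delta$ is homogeneous of degree at most $n$, and its lexicographically first coefficient is $\pm1$. So the constant term of $\zeta$ is zero.

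Over a standard chart $\mathbb A^{nN}\subset\Pi$, the mixed space is $X\times\mathbb A^{nN}$. By (A1) we may take $\tilde\beta$ to be an extension of the pull-back of $\beta$ to this open set. Restriction to the chart shows that the constant term of $\zeta$ is $\alpha\cap q_*\rho^!\beta$.
\end{proof}

\section{The vanishing results}

We now apply Proposition \ref{key} with $T=R$ and two choices of $P$. The class $\beta$ is built in the same way both times.

Let $\bA_V\subset\bA$ be the closed subscheme where $\sigma$ is a section of $E\otimes V$, and put $\bQ_V=\bQ\cap\bA_V$. Let $\bA_V^\circ\subset\bA_V$ be the open subset where the $\sigma_a$ alone generate $E$ generically. Setting $\phi=0$ embeds $S\times R$ in $\bQ_V$. So, by the choice of $D$, the sheaf
$$\cF_0=\pi_*\bigl(\End E\otimes P(D)\bigr)$$
is a vector bundle on $S\times R$, and $\bA_V^\circ$ is its total space. On $\bA_V^\circ$ the section $\rho$ is the image of the tautological section under the natural map $\cF_0\to\cF$.

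The graph of the projection $\bA_V^\circ\to R$ has a class in $A_*(\bA_V^\circ\times R)$. Using (A1), we extend it to a class $\beta\in A_*(\bA_V\times R)$. We also regard $\beta$ as a class on $\bA\times R$.

\subsection{Coprime rank and degree}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $C\subset Y$ be an open neighborhood of $o$, and put $C^\circ=C-o$. Let $L$ be a line bundle on $Y\times C$ with fibers $L_c=\cO_Y(c-o)$. After shrinking $C$, we may assume for $1\le i\le r$ that $L_c^i$ is nontrivial for every $c\in C^\circ$, and that $R^1\pi_*L^i$ is free of rank $g-1$ on $C^\circ$. Take
$$S=C^\circ\times\PP^{\,r(g-1)-1},\qquad P=L\boxtimes\cO(1).$$
Then $\bB=S$. Each $\cH_\lambda$ is a sum of $r(g-1)$ line bundles pulled back from $\PP^{\,r(g-1)-1}$, so $\ctop(\cH_\lambda)=0$. Proposition \ref{key} with $\alpha=1$ gives $q_*\rho^!\beta=0$.

We evaluate this class. At a point of $\bQ_V$ the bundle $E$ is stable, by Lemma \ref{ss}. A nonzero map $E\to E\otimes L_c$ would be an isomorphism, and this would force $L_c^r\cong\cO_Y$. Thus $H^0(\End E\otimes L_c)=0$ and $\phi=0$. It follows that $\bQ_V\subset\bA_V^\circ$, so $\rho^!\beta$ can be computed from the graph. It also follows that $\cF_0$ is a subbundle of $\cF$ on $S\times R$. The quotient is $W\otimes\cO(1)$, where
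$$W=R^1\pi_*(\End\cE\otimes L)$$
is a bundle of rank $r^2(g-1)$ on $C^\circ\times M_{r,d}$. By (A3),
$$\ctop(W\otimes\cO(1))=q_*\rho^!\beta=0\qquad\text{in }A^*(S\times R).$$

Since $R$ is a projective bundle over $M_{r,d}$, the same vanishing holds on $S\times M_{r,d}$. Put $\eta=c_1(\cO(-1))$. By (A2) and the splitting principle,
$$\sum_jc_{r^2(g-1)-j}(W)\,(-\eta)^j=0 .$$
The powers $\eta^j$ with $j<r(g-1)$ form a basis over $A^*(C^\circ\times M_{r,d})$, and the higher powers vanish. Therefore $c_i(W)=0$ for $i>r(r-1)(g-1)$.

Finally we let $c$ tend to $o$. The class $\xi=-R\pi_*(\End\cE\otimes L)$ in $K^0(C\times M_{r,d})$ restricts to $[W]$ over $C^\circ$. Under the inclusion $\iota$ of $o\times M_{r,d}$ it restricts to $[T_{M_{r,d}}]-1$. For $i>r(r-1)(g-1)$, property (A1) shows that $c_i(\xi)$ lies in the image of $\iota_*$. The normal bundle of $\iota$ is trivial, so $\iota^*\iota_*=0$. Hence $c_i(T_{M_{r,d}})=\iota^*c_i(\xi)=0$.
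\end{proof}

\subsection{Chern classes of $R$}

For the rest of the paper, $r$ and $d$ are arbitrary, $\kk=\CC$ and $A_*=\CH_*$.

\begin{prop}\label{Rvan}
We have $r!\,c_{\dim R-j}(T_R)=0$ in $\CH_j(R)$ for $j\le r(g-1)$.
\end{prop}

\begin{proof}
Take $S=\PP^n$ and $P=\cO_S(1)$, and put $t=c_1(\cO_S(1))$. Then $\bB$ is the total space of $\bigoplus_{i=1}^r\cO(i)$, and $\cH_i=\cO(i)^{\oplus g}$.

Let $K=R\pi_*(E\otimes V)$, a perfect complex on $\bA$. By Lemmas \ref{ss} and \ref{V}(b), its restriction to $\bQ_V$ is a vector bundle of rank $r\delta$. This bundle has the nowhere vanishing section $\sigma$. So on $\bQ_V$ we have
\begin{equation}\label{gamma}
\ctop(K(1))=t\gamma,\qquad\text{where}\quad\gamma=\sum_{i<r\delta}c_i(K)\,t^{r\delta-1-i}.
\end{equation}
Note that $\gamma$ is defined on all of $\bA$.

The section $\phi\sigma$ of $K(1)$ on $\bQ_V$ vanishes exactly on $S\times R$, which lies in $\bA_V^\circ$. We claim that
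\begin{equation}\label{euler}
(\phi\sigma)^!\rho^![\bA_V^\circ]=\ctop(T_R(1))\cap[S\times R].
\end{equation}
To see this, let $\cF'$ be the kernel of the following map of bundles on $S\times R$:
\begin{align*}
\cF\oplus\pi_*\bigl(E\otimes V\otimes P(D)\bigr)&\longrightarrow\pi_*\bigl(E\otimes V\otimes P(D)|_D\bigr),\\
(\psi,\sigma')&\longmapsto\psi\sigma-\sigma'|_D .
\end{align*}
By Lemma \ref{V}(b) there is an exact sequence $0\to K(1)\to\cF'\to\cF\to0$. The pair $(\rho,\phi\sigma)$ is a section of $\cF'$ on $\bA_V^\circ$. By functoriality of Gysin maps \cite[Theorem 6.5]{Ful}, the left side of \eqref{euler} equals $(\rho,\phi\sigma)^![\bA_V^\circ]$. This section is the image of the tautological section under a linear map $\cF_0\to\cF'$. That map is injective on fibers, because $\sigma$ generates $E$ generically. So (A3) gives the class $\ctop(\cF'/\cF_0)$. By \eqref{TR} we have $[\cF'/\cF_0]=[T_R(1)]$, and \eqref{euler} follows.

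The map $q$ sends $S\times R$ to the zero section of $\bB$, whose class is $r!\,t^r$. Identify $\CH_*(\bB\times R)$ with $\CH_*(S\times R)$. Then \eqref{gamma} and \eqref{euler} give
$$r!\,t^r\,\ctop(T_R(1))=q_*\bigl(\ctop(K(1))\cap\rho^!\beta\bigr)=t\cap q_*\rho^!(\gamma\cap\beta).$$
Now take $n=rg$. Each $\ctop(\cH_\lambda)$ is a multiple of $t^{rg}$, so Proposition \ref{key} applies with $\alpha=t$ and shows that the right side is zero. The coefficients of $t^r,\dots,t^{rg}$ on the left side give the result.
\end{proof}

The next Chern class of $R$ does not vanish. The following formula is proved in the Appendix.

\begin{prop}\label{Rlead}
$\displaystyle\int_Re^\Theta\,c_{\dim R-r(g-1)-1}(T_R)=r\delta\,\tau_r$.
\end{prop}

\subsection{From $R$ to $M_{r,d}$}

Write $\oM_n=\oM_{nr_0,nd_0}$, with $\oM_0$ a point. The rational constructible functions on $\coprod_n\oM_n$ form a commutative graded ring, the product being push-forward along the direct sum maps. We work modulo degrees greater than $m$.

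Let $\psi_k$ be push-forward along $E\mapsto E^{\oplus k}$. Let $s_n$ be the indicator function of the stable locus in $\oM_n$. Let $f_n$ be the push-forward of $1_{R_n}$ to $\oM_n$; its values are the Euler characteristics of the fibers. Put
\begin{equation}\label{eps}
\epsilon_n=\sum_{k\mid n}\frac1{k^2}\,\psi_k(s_{n/k}).
\end{equation}

The points of $\coprod\oM_n$ are the polystable bundles of slope $\mu$. We may therefore write a function as a formal series in commuting variables $x_E$, one for each stable bundle $E$ of slope $\mu$. The product becomes the product of series, and $\psi_k(s_n)$ is the sum of the $x_E^k$ with $\rank E=nr_0$. In this notation we set
$$\Upsilon=\prod_E(1-x_E)^{\rank E}=\exp\Bigl(-\sum_{n\ge1}nr_0\,\epsilon_n\Bigr).$$

\begin{lemm}\label{funeq}
$\displaystyle\sum_{n=0}^mf_n\,\Upsilon^{\,\delta+nr_0(g-1)}=1$.
\end{lemm}

\begin{proof}
Fix $0<n\le m$. Consider the pairs $F'\subset F\subset V$ with $F\in R_n$ and $F'\in R_{n'}$ for some $n'\le n$. Give a pair the weight $(-1)^l$ if $F/F'$ is a direct sum of $l\ge0$ stable bundles, and the weight zero otherwise. We push this constructible function forward to $\oM_n$ in two ways.

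First fix $F$, and let $\bigoplus F_i^{\oplus m_i}$ be its largest polystable quotient of slope $-\mu$. The choices of $F'$ with nonzero weight form a union of products of Grassmannians. Their weighted Euler characteristic is $\prod_i(1-1)^{m_i}=0$. So the push-forward is zero.

Next fix $F'$ and the isomorphism class $\bigoplus F_i^{\oplus l_i}$ of $F/F'$, where the $F_i$ are distinct stable bundles of slope $-\mu$. By Lemma \ref{V}(b) and Riemann--Roch,
$$\dim\Hom(F_i,V/F')=\rank F_i\cdot\bigl(\delta+n'r_0(g-1)\bigr).$$
A choice of $F$ determines subspaces $W_i\subset\Hom(F_i,V/F')$ of dimension $l_i$.

Conversely, given such subspaces, consider the map $\bigoplus W_i\otimes F_i\to V/F'$. Its image has slope at least $-\mu$. Lemma \ref{V}(a), applied to the preimage in $V$, shows that the slope equals $-\mu$. The kernel is then of the form $\bigoplus W_i'\otimes F_i$ with $W_i'\subset W_i$, and so it is zero. Thus the choices of $F$ form the product of the Grassmannians of the $W_i$.

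Summing their Euler characteristics with signs over all $(l_i)$ gives $\Upsilon^{\,\delta+n'r_0(g-1)}$. So the push-forward is the degree $n$ part of the left side of the asserted identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Define the order of a constructible function $f$ as the least $j$ with $\csm_j(f)\ne0$. MacPherson's transformation commutes with proper push-forward, and sends $1_X$ to $c(T_X)\cap[X]$ for $X$ smooth and projective \cite{Mac}, \cite[Example 19.1.7]{Ful}. Push-forwards of such functions $1_X$ span all constructible functions, so the transformation also commutes with exterior products. Hence $\psi_k$ does not lower the order, and the order of a product is at least the sum of the orders.

Put $g_n=nr_0(g-1)+1$. By Lemma \ref{funeq} and induction,
$$f_n=nr_0\delta\,\epsilon_n+(\text{a linear combination of products }\epsilon_{n_1}\cdots\epsilon_{n_l}),$$
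where $l\ge2$ and $n_1+\dots+n_l=n$. By Proposition \ref{Rvan}, the order of $f_n$ is at least $g_n$. Also $g_{n_1}+\dots+g_{n_l}=g_n+l-1>g_n$. By induction, $\epsilon_n$ has order at least $g_n$, and the products do not contribute in dimension $g_n$. Proposition \ref{Rlead} then gives $\int e^\Theta\cap\csm_{g_n}(\epsilon_n)=\tau_{nr_0}$. The map $E\mapsto E^{\oplus k}$ pulls $\Theta$ back to $k\Theta$. So $\psi_k(\epsilon_n)$ has order exactly $g_n$, and
\begin{equation}\label{lead}
\int e^\Theta\cap\csm_{g_n}\bigl(\psi_k(\epsilon_n)\bigr)=k^{g_n}\,\tau_{nr_0}.
\end{equation}

M\"obius inversion of \eqref{eps} gives
$$s_n=\sum_{k\mid n}\frac{\mob(k)}{k^2}\,\psi_k(\epsilon_{n/k}).$$
For $n=m$, the unique nonzero term of least order is the one with $k=\ell$. Together with \eqref{lead}, this proves (a).

For (b), the same inversion gives
$$\sum_n1_{\oM_n}=\prod_E(1-x_E)^{-1}=\exp\sum_{k,n\ge1}\frac{\psi_k(s_n)}k=\exp\sum_{k,n\ge1}\frac{\varphi(k)}{k^2}\,\psi_k(\epsilon_n).$$
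In degree $m$, the term $\varphi(m)m^{-2}\psi_m(\epsilon_1)$ has order $g_1$, and every other term has larger order. Now apply \eqref{lead}.
\end{proof}

\section{Appendix}

Here we prove Proposition \ref{Rlead}, working in rational equivariant cohomology. Let $S$ be a point and $P=\cO_Y$. Let $\CC^\times$ scale $\phi$, with equivariant parameter $t$. The choice $S=\PP^n$, $P=\cO(1)$ in Proposition \ref{Rvan} gives the mixed spaces of this action, so \eqref{gamma} and \eqref{euler} hold equivariantly.

The map $q:\bQ\to\bB=\mathbb A^r$ is proper, and the weights of $\bB$ are $t,2t,\dots,rt$. The equivariant integral of a class on $\bQ$ is therefore its push-forward to $\bB$ divided by $r!\,t^r$.

\smallskip\noindent\emph{Step 1: the virtual class.}
Let $\bA'$ be the scheme of triples in which both $\phi$ and $\sigma$ may have poles along $D$. We take $D$ so large that $H^1(E(D))=0$ on $\bQ$ as well. Near $\bQ$, the scheme $\bA'$ is then open in a vector bundle over the stack of bundles, so it is smooth. The polar parts of $\phi$ and $\sigma$ cut out $\bQ$. Their localized top Chern class is a virtual class $[\bQ]\vir$, with virtual tangent bundle
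$$\sum_bR\pi_*E\otimes t_b^{-1}+R\pi_*\End E\otimes(e^t-1).$$

The subscheme $\bA_V\subset\bA'$ is cut out by the image of $\sigma$ in $\pi_*(E\otimes\cO(D)^{\oplus N}/V)$. By Lemmas \ref{ss} and \ref{V}(b), this section is transverse to zero along $\bQ_V$. So the push-forward of $\rho^![\bA_V]$ to $\bQ$ is
$$\ctop\bigl(\pi_*(E\otimes\cO^{\oplus N}/V)\bigr)\cap[\bQ]\vir=c_r(E|_o)^v\cap[\bQ]\vir .$$
Let $y$ and $h$ be formal variables, and define $\Theta$ on $\bQ$ by \eqref{theta}. From \eqref{gamma} and \eqref{euler} we obtain
\begin{equation}\label{RQ}
\sum_jt^j\int_Re^{h\Theta}c_{\dim R-j}(T_R)=\sum_{i<r\delta}t^{r\delta-i}\,[y^i]\int_{[\bQ]\vir}\Xi,
\end{equation}
where $[y^i]$ takes the coefficient of $y^i$ and
$$\Xi=c_r(E|_o)^v\,e^{h\Theta}\sum_ic_i(K)y^i .$$
Topologically $K=N\,R\pi_*E-v\,E|_o$. So $\Xi=\Phi(R\pi_*E)\,\Psi(E|_o)$, for the multiplicative classes attached to the series
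$$\Phi(x)=(1+yx)^Ne^{-hx},\qquad\Psi(x)=\Bigl(\frac x{1+yx}\Bigr)^ve^{h(\mu+1-g)x}.$$

\smallskip\noindent\emph{Step 2: triples with one section.}
Let $\bQ_{j,d'}$ be the scheme of triples of rank $j$ and degree $d'$ with a single section, with its virtual class defined as above. The proof of Lemma \ref{cosection} gives a surjection $\kappa$ from the bundle of polar parts onto $\bigoplus_{i=1}^jH^1(\cO_Y)\otimes e^{it}$, and shows that $\ker\kappa$ contains the normal cone. Intersecting the cone with the zero section of $\ker\kappa$ gives a class $[\bQ_{j,d'}]^{\rm red}$ of dimension $d'+j$, with
$$[\bQ_{j,d'}]\vir=(j!\,t^j)^g\,[\bQ_{j,d'}]^{\rm red}.$$

Consider the open subset of $\mathbb A^j$ where the characteristic polynomial has distinct roots. \'Etale locally on it, $E$ is a sum of $j$ eigenline bundles, each with a nonzero section. So $\bQ_{j,d'}$ is smooth over this subset, and its fiber is the disjoint union of the products of symmetric powers $Y^{(i_1)}\times\dots\times Y^{(i_j)}$ with $\sum i_l=d'$. There it has dimension $d'+j$, and the reduced class is the fundamental class. Pushing forward to $\mathbb A^j$, we find for any equivariant class $\alpha$ that
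\begin{equation}\label{one}
\int_{[\bQ_{j,d'}]\vir}\alpha=(j!\,t^j)^{g-1}\Bigl(\sum_{i_1+\dots+i_j=d'}\int_{Y^{(i_1)}\times\dots\times Y^{(i_j)}}\alpha|_{t=0}+O(t)\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: localization.}
We apply the virtual localization formula \cite{GP} for $G$, with $w_a=c_1(t_a)$. The fixed loci are the products $\prod_a\bQ_{r_a,d_a}$ with their product virtual classes, and on them $E=\bigoplus E_a\otimes t_a$. The virtual normal bundle is
$$\sum_{a\ne b}R\pi_*E_a\otimes t_at_b^{-1}+\sum_{a\ne b}R\pi_*(E_a\otimes E_b^\vee)\otimes t_at_b^{-1}(e^t-1).$$
The Euler class of the second sum is $1+O(t)$. The first sum and $\Xi$ contribute factors that are multiplicative in each $E_a$. So \eqref{one} gives
$$\int_{[\bQ]\vir}\Xi=t^{r(g-1)}\bigl(J+O(t)\bigr),$$
where $J$ is the coefficient of $z^ru^{d+r(1-g)}$ in
\begin{equation}\label{prod}
\prod_{a=1}^N\sum_{j\ge0}(j!)^{g-1}z^jZ_a^j=\exp\Bigl(\sum_{j\ge1}\tau_jz^j\sum_{a=1}^NZ_a^j\Bigr).
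\end{equation}
Here, with $L$ the line bundle of the universal divisor on $Y\times Y^{(i)}$,
$$Z_a=\sum_{i\ge0}u^{i+1-g}\int_{Y^{(i)}}\frac{\Phi(R\pi_*L\otimes t_a)\,\Psi(L|_o\otimes t_a)}{\prod_{b\ne a}\ctop(R\pi_*L\otimes t_at_b^{-1})},$$
and $\ctop$ denotes the equivariant Euler class.

\smallskip\noindent\emph{Step 4: residues.}
Let $\eta=c_1(L|_o)$, and let $\theta$ be the theta class on $Y^{(i)}$. Then
$$\operatorname{ch}(R\pi_*L)=(i+1-g-\theta)e^\eta,\qquad\int_{Y^{(i)}}\eta^{i-l}\,\frac{\theta^l}{l!}=\binom gl;$$
see \cite[Chapter VIII]{ACGH} or \cite[\S3]{MO}. For power series $\psi$ and $\lambda$ with $\lambda(0)$ invertible, it follows that
$$\int_{Y^{(i)}}\psi(\eta)\,\lambda(R\pi_*L)=\Res_{\eta=0}\ \psi\,\Bigl(\frac\lambda\eta\Bigr)^{i+1-g}\Bigl(\frac1\eta-\frac{\lambda'}\lambda\Bigr)^gd\eta .$$
Put $u(x)=\Phi(x)^{-1}\prod_b(x-w_b)$. Apply the formula with $x=w_a+\eta$, $\psi=\Psi(x)$ and $\lambda=\eta/u(x)$. It shows that $Z_a$ is the expansion of $\Psi\cdot(u'/u)^{g-1}$ in the local coordinate $u$ at $x=w_a$. The coefficient of $u^\chi$ in $\sum_aZ_a^j$ is therefore
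$$\sum_a\Res_{x=w_a}\Psi^j\,(u'/u)^{j(g-1)+1}\,u^{-\chi}\,dx .$$
Each coefficient of this series in $y$ and $h$ is the sum of all finite residues of a rational function of $x$, and is a polynomial in the $w_a$. We now set $w=0$. With $\varepsilon=\chi-j(\mu+1-g)$, the sum becomes
\begin{equation}\label{res}
\Res_{x=0}\Bigl(\frac{1+yx}x\Bigr)^{j\delta+N\varepsilon}\Bigl(h+\frac N{x(1+yx)}\Bigr)^{j(g-1)+1}e^{-\varepsilon hx}\,dx .
\end{equation}

If $j\le r$ and $\varepsilon<0$, then \eqref{gap} shows that there is no pole, so \eqref{res} is zero. In any term of \eqref{prod} that contributes to $J$, the values of $\varepsilon$ add up to zero. Hence only factors with $\varepsilon=0$ matter.

For such a factor, $j\delta$ is an integer and $j\delta\ge j(g-1)+1$. So $(1+yx)^{j\delta-l}x^{-j\delta-l}$ has zero residue for $1\le l\le j(g-1)+1$, and \eqref{res} equals
$$j\delta\,y^{j\delta-1}h^{j(g-1)+1}.$$
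A product of $k$ such factors of total rank $r$ has degree $r\delta-k$ in $y$. Therefore
$$[y^{r\delta-1}]\,J|_{w=0}=r\delta\,\tau_r\,h^{r(g-1)+1}.$$
On the right side of \eqref{RQ}, only $i=r\delta-1$ contributes to the coefficient of $t^{r(g-1)+1}$. Comparing this coefficient on the two sides proves Proposition \ref{Rlead}.\qed

\end{document}
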